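\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{CorollaryB}{Corollary B}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}{Question}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\Sph{\mathbb S}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cV{\mathcal V}
\def\vep{\varepsilon}
\def\Int{\operatorname{int}}
\def\vol{\operatorname{vol}}

\title{A robustly transitive singular attractor without dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Morales, Pacifico and Pujals proved that robustly transitive singular sets of three-dimensional flows are partially hyperbolic. We show that this fails in every higher dimension, even for attractors. For each $n\geq4$ we construct on $S^1\times S^{n-1}$ a $C^1$ robustly transitive attractor which contains singularities, all of them hyperbolic, and over which the tangent flow has no dominated splitting. In particular, a robustly transitive singular attractor need not be singular-hyperbolic, contrary to a recent suggestion of Arbieto, Britto, Morales and Rego.
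\end{abstract}

\section{Introduction}

\subsection{Motivation}

A guiding principle of differentiable dynamics is that a property which survives all $C^1$ perturbations should come from an invariant structure of the derivative. For diffeomorphisms, Bonatti, D\'iaz and Pujals \cite{BDP} proved that every robustly transitive set has a dominated splitting. For the tangent flow of a vector field this is false: the suspension of a diffeomorphism of Bonatti and Viana \cite{BV} is a counterexample without singularities, see \cite{CLYZ}.

Singularities impose further restrictions, and it is natural to expect that they restore the splitting. In dimension three they do. By the theorem of Morales, Pacifico and Pujals \cite{MPP}, a robustly transitive singular set is, up to reversing time, a {\em singular-hyperbolic} attractor: its tangent bundle has a dominated splitting into a contracted bundle and a bundle on which volume is expanded.

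In higher dimensions, partial hyperbolicity of robustly transitive singular sets has been obtained under additional hypotheses. The papers \cite{LGW,MM,ZGW} assume that all nearby periodic orbits have the same index. Wen and Yang \cite{WY} assume that the vector field is generic and away from homoclinic tangencies. Without such hypotheses one has a weak hyperbolicity of the extended linear Poincar\'e flow, due to da Luz \cite{dL}, but this does not give a splitting for the tangent flow.

The known examples point in the same direction. The robustly transitive attractors of \cite{BPV,BKR} have a strong stable bundle. So do the wild attractor of Turaev and Shilnikov \cite{TS} and the chain recurrence class with heterodimensional cycles of Li, Yang, Yang and Zheng \cite{LYYZ}. (See also \cite{BLY} for a robustly chain transitive attractor with singularities of different indices.) Recently Arbieto, Britto, Morales and Rego \cite{ABMR} constructed, in dimension at least five, robustly transitive singular attractors which are not sectional-hyperbolic. Their attractors are still singular-hyperbolic, and they suggest that every robustly transitive singular attractor is.

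We show that this is not so. From dimension four on, a robustly transitive singular attractor may have no dominated splitting at all.

\subsection{Statement of the results}

Let $\mathscr X^1(M)$ be the space of $C^1$ vector fields on a closed manifold $M$. We write $\phi^Y_t$ for the flow of $Y$ and $\Phi^Y_t=D\phi^Y_t$ for its tangent flow. An open set $U$ is a {\em trapping region} if $\phi^Y_t(\overline U)\subset U$ for all $t>0$, and we then put
\[\Lambda_Y=\bigcap_{t\geq0}\phi^Y_t(\overline U).\]
This set is an {\em attractor} if it is transitive, that is, if it is the $\omega$-limit set of one of its points. The attractor is {\em robustly transitive} if $\Lambda_{Y'}$ is transitive for all $Y'$ in a $C^1$ neighborhood of $Y$. It is {\em singular} if it contains singularities and all of them are hyperbolic.

A {\em dominated splitting} over a compact invariant set $\Lambda$ is a $\Phi_t$-invariant splitting $T_\Lambda M=\cE\oplus\cF$ into nonzero bundles of constant dimension such that, for some $C,\beta>0$,
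\[\|\Phi_t|_{\cE(p)}\|\cdot\|\Phi_{-t}|_{\cF(\phi_t(p))}\|\leq Ce^{-\beta t}\qquad(p\in\Lambda,\ t\geq0).\]
Both partial hyperbolicity and singular-hyperbolicity require such a splitting.

\begin{TheoremA}
Let $n\geq4$, and let $M$ be the connected sum of $S^1\times S^{n-1}$ with any closed connected $n$-manifold. There are a non-empty open set $\cV\subset\mathscr X^1(M)$ and an open set $U\subset M$ such that, for every $Y\in\cV$, the set $U$ is a trapping region and
\begin{itemize}
\item $\Lambda_Y$ is a homoclinic class, and in particular is transitive;
\item $\Lambda_Y$ contains singularities, all hyperbolic of stable index $n-1$;
\item $\Lambda_Y$ contains hyperbolic periodic orbits of stable indices $1$ and $n-2$;
\item the tangent flow has no dominated splitting over $\Lambda_Y$.
\end{itemize}
\end{TheoremA}

\begin{Remark}
The bound $n\geq4$ is optimal by \cite{MPP}. Since $\cV$ is open, Theorem A also shows that the hypothesis on homoclinic tangencies cannot be removed from \cite[Theorem B]{WY}.
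\end{Remark}

For singular-hyperbolicity to fail, no condition on the manifold is needed once the dimension is at least five.

\begin{CorollaryB}
Every closed manifold of dimension at least five carries a robustly transitive singular attractor, contained in a ball, which has no dominated splitting $\cE\oplus\cF$ such that volume is uniformly expanded on $\cF$.
\end{CorollaryB}

\begin{Remark}
In the terminology of Gonchenko, Kazakov and Turaev \cite{GKT}, these attractors are not pseudohyperbolic, and yet no small perturbation creates a stable periodic orbit in them. Those authors expect a dichotomy between these two possibilities, and allow that for flows it may require an extended notion of pseudohyperbolicity. Our examples show that an extension is indeed needed for singular attractors.
\end{Remark}

\subsection{Idea of the construction}

The flow has a cross-section whose return map is a skew product over a piecewise expanding interval map. The discontinuities come from Lorenz-like singularities. To rule out domination it is enough to have two fixed points: one with a single stable direction, and one whose strongest contraction is non-real.

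The difficulty is robust transitivity. The fibers are neither contracted nor foliated by strong stable leaves. In similar situations, Bonatti and Shinohara \cite{BS} showed that small perturbations can expel periodic orbits from a quasi-attractor.

We prevent this by surrounding the attractor with an unstable manifold. One branch of the return map has an invariant sphere in its fixed fiber. The unstable manifold of this sphere is a hypersurface of the cross-section, and the singularities pinch its two ends, so that it closes up. The images of all the other branches are placed {\em inside} this closed hypersurface. A blender puts the hypersurface in the closure $H$ of the unstable manifold of one periodic orbit. We can then cover the rest of the attractor by compact sets with boundary in $H$ and with arbitrarily small volume. This forces the attractor to equal $H$.

Several ingredients are borrowed. Blenders are due to Bonatti and D\'iaz \cite{BD}, and we use the covering form of Nassiri and Pujals \cite{NP}. The use of volume contraction in place of uniform contraction goes back to \cite{BV}; Potrie \cite[Appendix A]{Po} applied it to attractors of diffeomorphisms. As in \cite{LYYZ}, we give up fiber contraction at a periodic orbit of a Lorenz-like flow, and we control the growth of curves by a cone field on the cross-section.

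\subsection{Further discussion}

The summand $S^1\times S^{n-1}$ is used to carry orbits to the inside of the closed hypersurface. Our method therefore does not decide the following.

\begin{Question}
Is every robustly transitive singular attractor contained in a ball partially hyperbolic?
\end{Question}

We use many singularities, so that the relevant branches of the return map are affine.

\begin{Question}
Can the attractor in Theorem A have a single singularity?
\end{Question}

Section \ref{s.prelim} collects standard tools. Section \ref{s.example} describes the example, states three robust properties and deduces Theorem A and Corollary B from them. These properties are proved in Sections \ref{s.return}, \ref{s.class} and \ref{s.density}.

\section{Preliminaries}\label{s.prelim}

\subsection{Invariant manifolds and trapping regions}

We use freely the stable manifold theorem, the inclination lemma and the persistence of horseshoes. The {\em homoclinic class} of a hyperbolic periodic orbit is the closure of the transverse intersections of its stable and unstable manifolds. It is transitive. Dominated splittings are continuous, and if $\cE\oplus\cF$ and $\cE'\oplus\cF'$ are dominated splittings over the same set with $\dim\cF\leq\dim\cF'$, then $\cF\subset\cF'$; see \cite[Appendix B]{BDV}. We also need two classical results.

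\begin{Lemma}[\cite{Co}]\label{l.conley}
Let $K$ be a compact forward invariant set of a smooth vector field $X$, and suppose that $\Lambda=\bigcap_{t\geq0}\phi_t(K)$ lies in $\Int K$. Then $\Lambda$ has an open neighborhood $U$ with $\overline U\subset\Int K$ which is a trapping region for all vector fields close to $X$.
\end{Lemma}

\begin{Lemma}[\cite{HPS}]\label{l.hps}
Let $S$ be a closed normally hyperbolic submanifold for a $C^1$ flow, or for a $C^1$ diffeomorphism defined near $S$. Every $C^1$ close system has a normally hyperbolic invariant submanifold $C^1$ close to $S$. Its local unstable manifold is $C^1$ close to that of $S$, and contains every point whose backward orbit stays in a fixed small neighborhood of $S$.
\end{Lemma}

\subsection{An obstruction to domination}

The following lemma rests on locating the flow direction in a dominated splitting, as in \cite{BGY,CLYZ}.

\begin{Lemma}\label{l.nodom}
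Let $\Lambda$ be a compact transitive set of $Y$ which contains
\begin{enumerate}[(a)]
\item a hyperbolic singularity $\sigma$ with $\dim W^u(\sigma)=1$, together with $W^u(\sigma)$;
\item a hyperbolic periodic orbit of stable index $1$;
\item a periodic orbit whose multipliers of least modulus are not real.
\end{enumerate}
Then there is no dominated splitting over $\Lambda$.
\end{Lemma}

\begin{proof}
Suppose that $\cE\oplus\cF$ is dominated, and take $p\in\Lambda$ with $\omega(p)=\Lambda$. If $Y(p)\in\cE(p)$, then $Y$ is tangent to $\cE$ on all of $\Lambda$, by invariance and continuity. Approaching $\sigma$ along $W^u(\sigma)$, we find that $\cE(\sigma)$ contains the unstable eigenline. This line has the largest exponent, so it lies in $\cF(\sigma)$, a contradiction.

Thus $Y(p)\notin\cE(p)$, and the angle between $Y(\phi_t(p))$ and $\cF$ tends to zero. Since $\omega(p)=\Lambda$, the field $Y$ is tangent to $\cF$ on $\Lambda$. On a periodic orbit, $1$ is therefore an eigenvalue of the period map on $\cF$, and all eigenvalues on $\cE$ have modulus less than $1$. By (b), $\dim\cE=1$. So every periodic orbit has a real multiplier which is strictly smallest in modulus. This contradicts (c).
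\end{proof}

\section{The example and its robust properties}\label{s.example}

Put $m=n-2\geq2$. We use coordinates $(x,y,z)\in\RR\times\RR^m\times\RR$. We write $y=(v,w)\in\RR^{m-1}\times\RR$, and also $y=\rho\omega$ with $\rho=|y|$ and $\omega$ in the unit sphere $\Sph\subset\RR^m$. Let $\nu=(0,1)\in\Sph$ and $D=\{|y|\leq2\}$.

\subsection{A row of Lorenz-like singularities}

Let $\kappa:\RR\to[0,2]$ be smooth and $1$-periodic, equal to $0$ on $[-0.45,0.45]$ and to $2$ near $1/2$. Let $X^0$ be the vector field
\begin{equation}\label{e.model}
\dot x=-\frac{\sin 2\pi x}{2\pi},\qquad \dot y=-\kappa(x)y,\qquad \dot z=-\frac z2 .
\end{equation}
For $c\in\mathbb Z+\frac12$, the point $\sigma_c=(c,0,0)$ is a hyperbolic singularity. Its eigenvalues are $1$, $-1/2$ and $-2$, the last with multiplicity $m$.

For $j\in\mathbb Z$, the field crosses the cylinder $(x-j)^2+z^2=1/64$ transversally and inwards. The orbit of $(j+t,y,1)$, $|t|<1/2$, reaches this cylinder, and the $(x,z)$-coordinates of the arrival point parametrize the open upper half circle as $t$ varies. Choose a smooth coordinate $u$ on a neighborhood of the closed upper half circle, the same for all $j$, with $u=\pm1$ at $(j\pm1/8,0)$. The passage from $\{z=1\}$ to the cylinder has the form
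\[\Pi(j+t,y)=(h(t),b(t)y),\]
where $h:(-\frac12,\frac12)\to(-1,1)$ is an increasing diffeomorphism, $0<b\leq1$, and $b(t)\to0$ as $|t|\to1/2$. We have $b(t)=1$ for $|t|\leq0.45$, and we choose $u$ so that $h(t)=2t$ there.

Let $a$ be a large integer, to be fixed below. The {\em block} $\cB$ is obtained from
\[\{|x|\leq4a+\tfrac14,\ y\in D,\ -\delta\leq z\leq1\}\]
by removing the open solid cylinders. Its top face is identified with $\hat\Sigma=[-4a-\frac14,4a+\frac14]\times D$. Orbits leave $\cB$ only through its intersections $\hat E_j$ with the cylinders, $|j|\leq4a$. We take $\delta>0$ so small that $|u|<1+1/(16a)$ on each $\hat E_j$. From now on $|j|\leq4a$ and $|c|<4a$.

The cross-section will be the top face with a hole:
\[O=\{|x|<0.35,\ |y|<\tfrac14\},\qquad \Sigma=\hat\Sigma\setminus O .\]
Accordingly, let $E_0=\hat E_0\setminus\Pi(O)$, where $\Pi(O)=\{|u|<0.7,\ |y|<\frac14\}$, and let $E_j=\hat E_j$ for $j\neq0$. Interiors and boundaries of subsets of $\hat\Sigma$ are always taken in $\RR^{m+1}$.

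\subsection{The shell and the strands}

We now define embeddings $G_j:\hat E_j\to\Int\hat\Sigma$, depending on a small $\vep>0$.

Let $\theta_s$ be the gradient flow of the function $-w$ on $\Sph$. It has a source at $\nu$ and a sink at $-\nu$. Moreover $D\theta_1(\nu)=e\cdot\mathrm{Id}$ and $\|D\theta_s\|\leq e$ for $|s|\leq1$. Take smooth functions $\chi,\zeta$ with values in $[0,1]$ such that $\chi(u)=1$ for $|u|\leq0.5$ and $\chi(u)=0$ for $|u|\geq0.6$, while $\zeta$ is non-decreasing, vanishes near $0$ and equals $1$ on $[\frac15,\infty)$. Define
\[G_0(u,\rho\omega)=\big(4au,\ (\vep\rho+(1-\vep)s)\,\theta_s(\omega)\big),\qquad s=\chi(u)\zeta(\rho).\]
This map is linear near $\rho=0$ and triangular in $(u,\rho,\omega)$ elsewhere. It is an orientation preserving embedding. Near $E_0$ we have $s=\chi(u)$. The set $G_0(E_0)$ is a closed {\em shell} around the cavity
\[G_0(\Pi(O))=\{|x|<2.8a,\ |y|<\tfrac\vep4+(1-\vep)\chi(x/4a)\}.\]

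Next let $\lambda=1/100$ and $r=1/50$. Choose $v_1,\dots,v_k$ in the ball $\{|v|\leq r\}\subset\RR^{m-1}$ such that
\begin{equation}\label{e.cover}
\{|v|\leq r\}\subset\bigcup_{j=1}^k\{|v-v_j|<\lambda r/2\}.
\end{equation}
The number $k$ depends only on $m$. Choose distinct numbers $w_j\in(0.49,0.51)$, $j\neq0$. Let $A$ be the linear map of $\RR^m$ which is one half of a quarter turn in the first two coordinates and the identity in the others. For $j\neq0$ put $G_j(u,y)=(au,g_j(y))$, where
\[g_j(v,w)=(\lambda v+v_j,\ \vep w+w_j)\quad(1\leq j\leq k),\qquad g_j(y)=\vep Ay+w_j\nu\quad\text{otherwise}.\]
We call the sets $G_j(E_j)$, $j\neq0$, the {\em strands}.

There is a constant $C_1$, independent of $a$ and $\vep$, such that near each $E_j$ the derivative of the $y$-component of $G_j$ has norm at most $C_1$ and $|\det DG_j|\leq C_1a\vep$. For $j=0$ this holds because $\rho\geq1/4$ at the points of $E_0$ where $\chi(u)\neq0$, and because the radial derivative is $\vep$.

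Let $C_0$ be the constant of Lemma \ref{l.passage} below, which depends only on $X^0$. We fix $a$, then the $w_j$, and then $\vep$, so that
\begin{equation}\label{e.constants}
\begin{gathered}
a\geq4(k+1)+4C_0+C_1(1+C_0)+2,\\
\vep\leq\tfrac1{200},\qquad C_0C_1a\vep\leq\tfrac14,\qquad 4\vep<\min_{i\neq j}|w_i-w_j|.
\end{gathered}
\end{equation}
The strands are then pairwise disjoint and lie in $\{|x|<2a,\ \frac13<|y|<\frac23\}$. Thus the strands and $\overline O$ are disjoint subsets of the cavity. In particular, the sets $G_j(E_j)$, including the shell, are pairwise disjoint subsets of $\Int\Sigma$.

\subsection{The vector field and its trapping region}

Attach to $\cB$ the handles $E_j\times[0,1]$, identifying $(p,0)$ with $p\in E_j$ and $(p,1)$ with $G_j(p)\in\Sigma$. Call the result $N$. Let $X$ be equal to $X^0$ on $\cB$ and to the unit field along $[0,1]$ on the handles. We use flow boxes as charts across the attaching faces. Then $X$ is smooth, and the same formulas define it on a slight thickening of $N$.

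\begin{Lemma}\label{l.embed}
For every closed connected $n$-manifold $M'$, the space $N$ embeds in $M=M'\#(S^1\times S^{n-1})$.
\end{Lemma}

\begin{proof}
The block is a ball with corners. All the maps $G_j\circ\Pi$ preserve orientation, so the handles are attached orientably. First attach to $\cB$ only the full handle $\hat E_0\times[0,1]$, using $G_0$. Up to rounding corners, the result $N_0$ is $S^1\times B^{n-1}$. Place it as a tubular neighborhood of a circle in a coordinate ball of $M'$. Deleting the open ball $\Omega=\Pi(O)\times(0,1)$ from $N_0$ leaves $N_1=\cB\cup(E_0\times[0,1])$.

Remove a small ball from $\Omega$, and another from the part of the coordinate ball outside $N_0$. Join the two boundary spheres orientably by a tube $S^{n-1}\times[0,1]$. This turns $M'$ into $M$. The modified coordinate ball is orientable, and the complement of $N_1$ in it is connected.

For $j\neq0$ the disc $E_j$ lies in $\partial N_0$ and the disc $G_j(E_j)$ lies in $\partial\Omega$. Join these pairs of discs by disjoint arcs in the complement of $N_1$, and thicken the arcs. Two embeddings of a disc with the same orientation are isotopic. Hence the $j$-th thickened arc can be parametrized as $E_j\times[0,1]$ with the prescribed attaching maps.
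\end{proof}

Extend $X$ from a neighborhood of $N$ to a smooth vector field on $M$. The return map of $X$ to $\Sigma$ is $F_X=G_j\circ\Pi$ on $\{|x-j|<\frac12\}$. In particular,
\begin{align}
F_X(x,y)&=\big(2a(x-j),\ g_j(y)\big)&&\text{if } j\neq0,\ |x-j|\leq0.45,\label{e.affine}\\
F_X(x,\rho\omega)&=\big(8ax,\ (1+\vep(\rho-1))\,\theta_1(\omega)\big)&&\text{if } |x|\leq\tfrac14.\label{e.central}
\end{align}
Three hyperbolic fixed points will be important. We use the same letters for their periodic orbits.
\begin{itemize}
\item The point $P=(0,\nu)$ has multipliers $8a$, $e$ (repeated $m-1$ times) and $\vep$. Its stable index is $1$.
\item The fixed point $Q$ of \eqref{e.affine} for $j=1$ has stable index $m$.
\item The fixed point $Q'$ of \eqref{e.affine} for $j=-1$ has the simple multipliers $\pm i\vep/2$. Its other multipliers have larger modulus.
\end{itemize}

In what follows, $Y$ belongs to a $C^1$ neighborhood of $X$, which will be reduced finitely many times. The continuations of $\sigma_c,P,Q,Q'$ keep their names.

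\begin{Lemma}\label{l.trap}
There is an open set $U$, with $\overline U\subset\Int N$, which is a trapping region for all $Y$ close to $X$ and contains $P,Q,Q'$ and all the $\sigma_c$. Every backward $Y$-orbit in $\Lambda_Y$ either converges to some $\sigma_c$ or runs through the handles infinitely often.
\end{Lemma}

\begin{proof}
Let $N'$ be $N$ minus the orbit segments of $X$ from $O$ to $\Pi(O)$. It is compact and forward invariant for $X$. By \eqref{e.model}, a backward orbit which stays in $\cB$ has $z=0$ and $y=0$. So it is a singularity $\sigma_c$ or lies on one of its unstable separatrices.

The singularities lie in $\Int N'$, and the separatrices leave $\cB$ through the relative interiors of the $E_j$. Orbits starting in $\Int\Sigma$ run through $\Int N'$, and they too can leave $\cB$ only through these relative interiors. Since every handle ends in $\Int\Sigma$, it follows that $\bigcap_{t\geq0}\phi^X_t(N')\subset\Int N'$. Lemma \ref{l.conley} gives $U$.

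The maximal invariant set of $X$ in $\cB$ consists of the $\sigma_c$. By upper semi-continuity and hyperbolicity, the same holds for $Y$. Hence a backward $Y$-orbit which eventually stays in $\cB$ converges to some $\sigma_c$.
\end{proof}

\subsection{Robust properties}

The first property describes the return map of a perturbation.

\begin{Proposition}\label{p.return}
The following hold for all $Y$ close to $X$.
\begin{enumerate}[label=(R\arabic*)]
\item The local stable manifold of $\sigma_c$ meets $\Sigma$ in a graph $L_c$ over $D$, which is $C^1$ close to $\{c\}\times D$. Let $L=\bigcup L_c$, and let $\Sigma_j$ be the component of $\Sigma\setminus L$ which meets $\{x=j\}$. The return map $F_Y:\Sigma\setminus L\to\Int\Sigma\cap\{|y|<3/2\}$ is an injective $C^1$ local diffeomorphism.

\item The map $F_Y|_{\Sigma_j}$ extends continuously to $\overline{\Sigma_j}$ and sends each adjacent $L_c$ to a single point of $W^u(\sigma_c)$, called a {\em tip}. As $Y\to X$, the maps $F_Y$ converge to $F_X$ in the $C^1$ topology on compact subsets of the domain of $F_X$. Moreover, if $Y_i\to X$ and $p_i\in\Sigma_j(Y_i)$ tend to $p$, then $F_{Y_i}(p_i)$ tends to the value at $p$ of the extension of $F_X|_{\Sigma_j}$.

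\item The derivative $DF_Y$ preserves the cone $\{|dy|\leq|dx|\}$, and multiplies $|dx|$ by at least $4$ on this cone.

\item $|\det DF_Y|\leq1/2$ on $\Sigma\setminus L$.
\end{enumerate}
\end{Proposition}

The other two properties identify the attractor.

\begin{Proposition}\label{p.class}
For all $Y$ close to $X$, the set $\overline{W^u(Q)}$ is the homoclinic class of $Q$. It contains $W^u(P)$ and every $W^u(\sigma_c)$.
\end{Proposition}

\begin{Proposition}\label{p.density}
For all $Y$ close to $X$, one has $\Lambda_Y=\overline{W^u(Q)}$.
\end{Proposition}

\subsection{Proofs of Theorem A and Corollary B}

\begin{proof}[Proof of Theorem A]
Let $U$ be given by Lemma \ref{l.trap}, and let $\cV$ be a small open neighborhood of $X$. By Propositions \ref{p.class} and \ref{p.density}, the set $\Lambda_Y$ is a homoclinic class for every $Y\in\cV$. Its singularities are the $\sigma_c$, and it contains their one-dimensional unstable manifolds. It contains $P$ and $Q$, whose stable indices are $1$ and $n-2$. It also contains $Q'$, whose multipliers of least modulus remain non-real. By Lemma \ref{l.nodom}, it has no dominated splitting.
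\end{proof}

\begin{proof}[Proof of Corollary B]
Let $X$ be the vector field constructed above on $M_0=S^1\times S^3$. This manifold embeds in $\RR^5$ with trivial normal bundle. So $M_0\times B^{d-4}$ embeds in a ball of any manifold of dimension $d\geq5$. On this product consider the field $(p,s)\mapsto(X(p),-\mu s)$, with $\mu$ so large that $M_0\times\{0\}$ is normally hyperbolic and attracting. Extend it to the whole manifold.

For a $C^1$ close field $Y$, Lemma \ref{l.hps} shows that the maximal invariant set of the product is the graph $M_Y$ of a $C^1$ small map $\psi$. The projection to $M_0$ conjugates the flow on $M_Y$ to the flow of the first component of $Y(p,\psi(p))$. This is a $C^1$ vector field close to $X$. By Theorem A, the maximal invariant set in $U\times B^{d-4}$ is a robustly transitive singular attractor.

Let $\cE\oplus\cF$ be a dominated splitting over it. Since $TM_Y$ dominates the normal stable bundle, either $\cF\subsetneq TM_Y$ or $\cF\supset TM_Y$. In the first case $(\cE\cap TM_Y)\oplus\cF$ is a dominated splitting of $TM_Y$, contrary to Theorem A. In the second case, consider a singularity. The trace of $DY$ on $TM_Y$ is close to $1-\frac12-4<0$, and the normal eigenvalues have negative real part. So volume on $\cF$ is contracted there.
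\end{proof}

\section{Passing the singularities: proof of Proposition \ref{p.return}}\label{s.return}

Fix $\tau\in(0,0.01)$ so small that, on each slab $\cB\cap\{|x-c|\leq\tau\}$, we have $\kappa=2$ and $\|DX^0-DX^0(\sigma_c)\|<1/200$. For $Y$ close to $X$ we then have
\begin{equation}\label{e.slab}
\|DY-\operatorname{diag}(1,-2\,\mathrm{Id},-\tfrac12)\|<1/100\quad\text{on the slabs}.
\end{equation}
Both fields point strictly out of the slab along $x=c\pm\tau$, and strictly into it along its other faces.

By the stable manifold theorem, the points which never leave the slab form a graph $C^1$ close to $\{x=c\}$. This gives $L_c$. A point on either side of the graph leaves through the face on that side. As the point tends to $L_c$, its exit point tends to $W^u(\sigma_c)$. If $Y\to X$ and the point tends to $\{x=c\}$, the time spent in the slab tends to infinity, and the exit point tends to $(c\pm\tau,0,0)$.

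Outside the slabs, orbits of $X^0$ reach a cylinder in a time bounded independently of $a$, and orbits of $Y$ follow them closely. This defines the passage map $\Pi_Y$. We have $F_Y=G_j^Y\circ\Pi_Y$ on $\Sigma_j$, where the transit map $G^Y_j$ along the handle is $C^1$ close to $G_j$ near $E_j$. Properties (R1) and (R2) follow. For (R3) and (R4) we need estimates which are uniform up to $L$.

\begin{Lemma}\label{l.passage}
There is $C_0\geq1$, depending only on $X^0$, with the following property for all $Y$ close enough to $X^0$ near $\cB$. If $\xi=(dx,dy)$ satisfies $|dy|\leq|dx|$ and $D\Pi_Y\xi=(du,dy')$, then
\[|dx|\leq C_0|du|\quad\text{and}\quad|dy'|\leq C_0|du|.\]
Moreover $|\det D\Pi_Y|\leq C_0$.
\end{Lemma}

\begin{proof}
Let $\xi\neq0$ be based at $p$. We follow the plane spanned by $Y(p)$ and $\xi$ under the tangent flow, and write it as the graph of a linear map $\Theta_t$ from the $(x,z)$-plane to the $y$-space. Let $J_t$ be the area of the projection to the $(x,z)$-plane of the parallelogram spanned by $\Phi_tY(p)$ and $\Phi_t\xi$.

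For $Y=X^0$ and $dx=1$, we have $\Theta_0(1,0)=dy$ and $\Theta_0(0,1)=2\kappa y+2\dot x\,dy$. So $\|\Theta_0\|<9$ and $J_0=1/2$. For nearby $Y$ it follows that
\[\|\Theta_0\|\leq10,\qquad J_0\geq|dx|/3 .\]

Suppose that the orbit starts in a slab. Order the coordinates as $((x,z),y)$ and put $\Delta=\operatorname{diag}(1,-\frac12)$. By \eqref{e.slab},
\[DY=\begin{pmatrix}\Delta+e_{11}&e_{12}\\ e_{21}&-2\,\mathrm{Id}+e_{22}\end{pmatrix},\qquad\|e_{il}\|\leq\frac1{100}.\]
The variational equation gives
\begin{align*}
\dot\Theta&=e_{21}+(-2\,\mathrm{Id}+e_{22})\Theta-\Theta(\Delta+e_{11}+e_{12}\Theta),\\
\dot J/J&=\operatorname{tr}(\Delta+e_{11}+e_{12}\Theta).
\end{align*}
The upper right derivative of $\|\Theta\|$ is at most $-\frac32\|\Theta\|+(1+\|\Theta\|)^2/100$, which is negative when $\|\Theta\|=10$. Hence $\|\Theta_t\|\leq10$ as long as the orbit is in the slab. During this time $\dot J/J\geq\frac12-\frac{22}{100}>0$, and
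\[\operatorname{div}Y\leq\tfrac12-2m+\tfrac{m+2}{100}<0.\]

The rest of the passage takes a bounded time. The tangent flow of $X^0$ preserves the $y$-space. So during this time it takes planes with $\|\Theta\|\leq10$ to graphs of bounded slope, and it changes $J$ and volume by bounded factors. By compactness, the same bounds, doubled, hold for $Y$ close to $X^0$. Thus on arrival at the cylinder
\[\|\Theta\|\leq C',\qquad J\geq|dx|/C',\qquad|\det\Phi|\leq C',\]
where $C'$ depends only on $X^0$.

The vector $D\Pi_Y\xi$ differs from the transported $\xi$ by a multiple of $Y$, and its $(x,z)$-component is $du\,\partial_u$. Therefore both $|dy'|$ and $J$ are bounded by a constant times $|du|$. This gives the first two estimates. Finally, up to a bounded coordinate factor, $|\det D\Pi_Y|$ is $|\det\Phi|$ times the ratio of the normal components of $Y$ at the two sections. This ratio is bounded.
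\end{proof}

Let $\xi$ be as in the lemma, and write $DF_Y\xi=(dx'',dy'')$. If $G^Y_j$ is close enough to $G_j$, then
\[|dx''|\geq(a-1)|du|,\qquad|dy''|\leq\big(C_1(1+C_0)+1\big)|du|,\]
and $|\det DF_Y|\leq2C_0C_1a\vep$. Now (R3) and (R4) follow from \eqref{e.constants}. This proves Proposition \ref{p.return}. \qed

\section{The homoclinic class: proof of Proposition \ref{p.class}}\label{s.class}

From now on we write $F=F_Y$ and
\[H=\Sigma\cap\overline{W^u(Q)}.\]
This set is compact, and $F(H\setminus L)\subset H$.

\subsection{Growth of horizontal curves}

A compact $C^1$ arc in $\Sigma$ is {\em horizontal} if it is tangent to the cone $\{|dy|\leq|dx|\}$. Its {\em width} is the length of its projection to the $x$-axis. By (R1), a horizontal curve meets each $L_c$ at most once, and does so transversally.

\begin{Lemma}\label{l.grow}
Every horizontal curve meets $W^s(Q)$ and every $W^s(\sigma_c)$ transversally.
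\end{Lemma}

\begin{proof}
Suppose that the curve meets at most one $L_c$. Then it has a compact subarc disjoint from $L$ with at least a third of its width. By (R3), the image of this subarc is horizontal and at least $4/3$ times as wide as the original curve. Widths are bounded, so after finitely many steps we obtain a curve which meets two of the $L_c$. This curve crosses some $\Sigma_j$ from side to side.

By (R2), the image of the crossing joins two tips, whose $x$-coordinates are close to $\pm a$ or to $\pm4a$. So it contains a horizontal curve $\gamma\subset\{|y|<3/2\}$ over the interval $[-2,2]$.

For $X$, the stable manifold of $Q$ contains the whole fiber $\{x=x(Q)\}$, by \eqref{e.affine}. For $Y$ it therefore contains a graph over $\{|y|\leq3/2\}$ which is $C^1$ close to this fiber. The curve $\gamma$ crosses that graph transversally. It also crosses $\Sigma_0$. The image of this last crossing runs from $x\approx-4a$ to $x\approx4a$, so it crosses every $L_c$ transversally.
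\end{proof}

The local unstable curve of $Q$ in $\Sigma$ is horizontal. By Lemma \ref{l.grow}, applied to its subarcs, transverse homoclinic points are dense in it. Hence $\overline{W^u(Q)}$ is the homoclinic class of $Q$. By Lemma \ref{l.grow} and the inclination lemma, this class contains every $W^u(\sigma_c)$. In particular,
\begin{equation}\label{e.tips}
\text{every tip belongs to }H.
\end{equation}

\subsection{The blender}

For $1\leq j\leq k$ let
\[R_j=\{|x-j|\leq\tfrac14,\ |v|\leq\tfrac18,\ |w-\tfrac12|\leq\tfrac18\}.\]
By \eqref{e.affine}, the map $F_X$ stretches each $R_j$ across all these boxes in the $x$-direction, and contracts it strictly inside them in the $y$-direction. The maximal invariant set of $\bigcup R_j$ is thus a horseshoe conjugate to the full shift on $k$ symbols. For $Y$ close to $X$ it is again such a horseshoe, and it contains $Q$. The unstable manifold of $Q$ is dense in the unstable set of the horseshoe. Consequently,
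\begin{equation}\label{e.horseshoe}
\text{a point with an infinite backward orbit in }\textstyle\bigcup R_j\text{ belongs to }H.
\end{equation}

Put $\eta=\lambda r$. A {\em vertical curve} is the graph of a $C^1$ map $w\mapsto(x(w),v(w))$ over $[\frac38,\frac58]$ such that
\[|x'|,|v'|\leq\eta,\qquad|x(\tfrac12)|\leq k+\tfrac12,\qquad|v(\tfrac12)|\leq r.\]

\begin{Lemma}\label{l.blender}
For $Y$ close to $X$, every vertical curve meets $H$.
\end{Lemma}

\begin{proof}
Given a vertical curve, use \eqref{e.cover} to choose $j$ with $|v(\frac12)-v_j|<\lambda r/2$. The preimage of the curve under the $j$-th branch of $F_X$ contains the graph over $[\frac13,\frac23]$ of
\[\tilde x(w)=j+\frac{x(w_j+\vep w)}{2a},\qquad\tilde v(w)=\frac{v(w_j+\vep w)-v_j}{\lambda}.\]
By \eqref{e.constants},
\[|\tilde x'|,|\tilde v'|\leq\frac\eta2,\qquad|\tilde x-j|\leq\frac18,\qquad|\tilde v|\leq\frac{\lambda r/2+\eta/8}{\lambda}=\frac{5r}8 .\]
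These bounds leave a margin which does not depend on the curve. The inverse branches of $F$ are $C^1$ close to those of $F_X$ on the compact sets involved. So for $Y$ close to $X$, the $F$-preimage of every vertical curve contains a vertical curve lying in some $R_j$.

Repeating this step gives nested compact subarcs of the original curve. A point of their intersection has all its preimages in $\bigcup R_j$. It belongs to $H$ by \eqref{e.horseshoe} and the forward invariance of $H$.
\end{proof}

By \eqref{e.central}, for $X$ the stable manifold of $P$ contains the segment $\{x=0,\ v=0,\ \frac13\leq w\leq\frac23\}$. For $Y$ it contains an arc $I$ which is $C^1$ close to this segment. Every arc $C^1$ close enough to $I$ contains a vertical curve.

Let $p$ be a point of the hypersurface $W^u_{\rm loc}(P)\cap\Sigma$, and let $\gamma\subset\Sigma$ be a short arc through $p$ transverse to it. By the inclination lemma, there are arcs converging to $I$ in the $C^1$ topology, each of which is mapped into $\gamma$ by an iterate of $F$. By Lemma \ref{l.blender} they eventually meet $H$, and hence so does $\gamma$. Since $\gamma$ is arbitrarily short, $p\in H$. Thus $W^u(P)\subset\overline{W^u(Q)}$, which completes the proof of Proposition \ref{p.class}. \qed

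\section{Enclosing the attractor: proof of Proposition \ref{p.density}}\label{s.density}

\subsection{An unstable hypersurface}

Let $\Sigma^*=\Sigma\cap\{|x|\leq1/(10a)\}$. It is the product of an interval with the annulus $\{\frac14\leq\rho\leq2\}$. The map $F_X$ sends $\Sigma^*$ into $\{|x|\leq0.8\}$, and the rest of $\Sigma_0$ into $\{|x|\geq0.8\}$. By (R2), for $Y$ close to $X$,
\begin{equation}\label{e.core}
F(\Sigma^*)\subset\{|x|<0.9\},\qquad\Sigma_0\cap F^{-1}(\Sigma_0)\subset\Sigma^*.
\end{equation}

\begin{Lemma}\label{l.tube}
For $Y$ close to $X$ there is a function $\rho_Y$ on $[-1,1]\times\Sph$, $C^1$ close to $1$, whose graph $T=\{\rho=\rho_Y(x,\omega)\}$ has the following properties.
\begin{enumerate}[(a)]
\item Every point of $T$ is the image under $F$ of a point of $T$, and $F(T\cap\Sigma^*)\subset T$.
\item Every point of $\Sigma^*$ with an infinite backward orbit in $\Sigma^*$ belongs to $T$.
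\item $T\subset H$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{e.central}, the sphere $S=\{0\}\times\Sph$ is invariant under $F_X$. It is normally hyperbolic because $\vep<e^{-1}$ and $e<8a$. Its local unstable manifold lies in $\{\rho=1\}$. Take the local unstable manifold of its continuation, given by Lemma \ref{l.hps}, and extend it over $[-1,1]$ by a fixed number of iterations. This gives $T$ and (a).

The maximal invariant set of $F_X$ in $\Sigma^*$ is $S$. So for $Y$ close to $X$, a backward orbit in $\Sigma^*$ eventually stays in the neighborhood of $S$ given by Lemma \ref{l.hps}. From then on it lies in $T$, and (b) follows from (a).

In the coordinates $(x,\omega)$, the map $F^{-1}:T\to T$ is $C^1$ close to
\[(x,\omega)\mapsto(x/8a,\ \theta_{-1}(\omega)).\]
The chain recurrent set of the latter map consists of the sink $(0,\nu)$ and the saddle $(0,-\nu)$, whose stable manifold is one-dimensional. By upper semi-continuity of the chain recurrent set and hyperbolicity, every orbit of $F^{-1}|_T$ converges to the continuation of one of these two points. The points which converge to the saddle lie in a countable union of $C^1$ curves. Since $\dim T=m\geq2$, the other points are dense in $T$. They belong to $W^u(P)$, so (c) follows from Proposition \ref{p.class}.
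\end{proof}

Let $V$ be the part of $\Sigma_0$ which lies on or inside $T$:
\[V=\{(x,\rho\omega)\in\Sigma_0:\ 0\leq\rho\leq\rho_Y(x,\omega)\}.\]

\begin{Lemma}\label{l.side}
$F(V)\cap\Sigma_0\subset V$.
\end{Lemma}

\begin{proof}
By \eqref{e.core}, it is enough to consider points of $V\cap\Sigma^*$. Those on $T$ are mapped into $T$. The others form a connected set. Its image lies in $\{|x|<0.9\}$ and avoids $T$, by Lemma \ref{l.tube}(a) and the injectivity of $F$. This image contains $F(0,\nu/2)$, whose radius is close to $1-\vep/2$. So the whole image lies inside $T$.
\end{proof}

\subsection{Sets with boundary in $H$}

We first fill in the cavity of $F(V)$.

\begin{Lemma}\label{l.spindle}
For $Y$ close to $X$ there is a compact set $K\subset\Int\hat\Sigma$ with $\partial K\subset H$ which contains $F(V)$ and every $F(\Sigma_j)$, $j\neq0$.
\end{Lemma}

\begin{proof}
Let $O'=\{|x|\leq0.4,\ |y|\leq\frac12\}$. Then $\overline O\subset\Int O'$, and a fixed neighborhood of $\partial O'$ lies in $V$ for all $Y$ close to $X$. Consider the compact set
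\[Z=G_0(\Pi(O'))=\{|x|\leq3.2a,\ |y|\leq\tfrac\vep2+(1-\vep)\chi(x/4a)\},\]
which does not depend on $Y$. We have $\partial Z=F_X(\partial O')$. Moreover, $\Int Z$ contains $F_X(\partial O)$ and all the strands. By (R2), for $Y$ close to $X$,
\[\partial Z\subset F(\Int V),\qquad F(\partial O)\subset Z,\qquad F(\Sigma_j)\subset Z\quad(j\neq0).\]

Put $K=Z\cup\overline{F(V)}$. Since $F(\Int V)$ is open and contains $\partial Z$, both $Z$ and $F(\Int V)$ lie in $\Int K$. By (R2), the set $\overline{F(V)}\setminus F(V)$ consists of tips. Also $V\setminus\Int V\subset T\cup\partial O$, and $F(\partial O)\subset Z$. So a point of $\partial K$ is either a tip or a point of $F(T\cap\Sigma_0)$. In both cases it belongs to $H$, by \eqref{e.tips} and Lemma \ref{l.tube}(c).
\end{proof}

The set $K$ contains the hole $O$, where $F$ is not defined. We therefore discard its middle part before iterating. Define
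\[K_0=K\setminus(\Sigma_0\cup O),\qquad K_{i+1}=\overline{F(K_i\setminus L)}.\]

\begin{Lemma}\label{l.volume}
A point which belongs to $K_i$ for infinitely many $i$ belongs to $H$.
\end{Lemma}

\begin{proof}
The set $\Sigma_0\cup O$ is the part of $\hat\Sigma$ strictly between $L_{-1/2}$ and $L_{1/2}$. So $K_0$ is a compact subset of $\Sigma$, and $\partial K_0\subset\partial K\cup L\subset H\cup L$.

Suppose that $K_i\subset\Sigma$ is compact and $\partial K_i\subset H\cup L$. By (R2), the set $K_{i+1}$ is the union of $F(K_i\setminus L)$ and finitely many tips. As $F(\Int K_i\setminus L)$ is open, a point of $\partial K_{i+1}$ is a tip or belongs to $F(\partial K_i\setminus L)$. Hence $\partial K_{i+1}\subset H$. By induction and (R4),
\[\partial K_i\subset H,\qquad\vol K_i\leq2^{-i}\vol K_0\qquad(i\geq1).\]

If $p\in K_i$ with $i\geq1$, then the open ball around $p$ of radius $\operatorname{dist}(p,H)$ avoids $\partial K_i$, and so it lies in $K_i$. If this happens for infinitely many $i$, the radius is zero.
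\end{proof}

\subsection{Proof of Proposition \ref{p.density}}

Since $U$ is a trapping region containing $Q$, we have $\overline{W^u(Q)}\subset\Lambda_Y$. Conversely, by Lemma \ref{l.trap}, a point of $\Lambda_Y$ lies either in some $W^u(\sigma_c)$ or on the orbit of a point $p\in\Sigma$ with an infinite backward orbit $p_i=F^{-i}(p)$, $i\geq0$. The first possibility is covered by Proposition \ref{p.class}. It remains to show that such a point $p$ belongs to $H$.

\smallskip\noindent{\em Case 1: $p_i\in\Sigma_0$ for all large $i$.} By \eqref{e.core}, $p_i\in\Sigma^*$ for all large $i$. By Lemma \ref{l.tube}, these points lie in $T\subset H$. Hence $p\in H$.

\smallskip\noindent{\em Case 2: $p_i\notin\Sigma_0$ for infinitely many $i$.} Let $i<l$ be two consecutive indices with this property. Then $p_l\in\Sigma_j$ for some $j\neq0$. So $p_{l-1}\in K$, and by (R2) this point satisfies $|y|<2/3$.

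If $i=l-1$, this shows that $p_i\in K$. Otherwise $p_{l-1},\dots,p_{i+1}$ all lie in $\Sigma_0$. The first of them lies in $V$, and by Lemma \ref{l.side} so do the others. Thus $p_i\in F(V)\subset K$.

In both cases $p_i\in K\cap(\Sigma\setminus\Sigma_0)=K_0$, and therefore $p\in K_i$. This holds for infinitely many $i$, so $p\in H$ by Lemma \ref{l.volume}. \qed

\end{document}
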